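\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defin}{Definition}
\theoremstyle{definition}
\newtheorem{ques}{Question}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\bad}{bad}
\DeclareMathOperator{\err}{err}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}}

\title{Simplicity for typical symmetric $(2g+1)$-IETs, $g\ge 2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every odd $d\ge5$, almost every symmetric exchange of $d$ intervals is simple. This answers a question of Veech positively for these permutations, in contrast with the negative answer of Chaika and Eskin for $d=3$. The same holds for every permutation of type W with two zeros of odd order, or with two zeros in a hyperelliptic component.
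\end{abstract}

\maketitle

\section{Introduction}

\begin{defin}
Let $T$ be an ergodic automorphism of a probability space $(X,\mu)$. A \emph{self-joining} is a measure on $X\times X$ that is preserved by $T\times T$ and projects to $\mu$ on both factors. We call $T$ \emph{2-simple} if each ergodic self-joining is $\mu\times\mu$ or is carried by the graph of an automorphism commuting with $T$.
\end{defin}

\begin{defin}
A \emph{permutation} $\pi$ is a pair of orderings of $\{1,\dots,d\}$, the top row and the bottom row. Given $\lambda\in\R^d_{\ge0}$, the corresponding \emph{$d$-IET} cuts $[0,\sum\lambda_a)$ into intervals $I_a$ of lengths $\lambda_a$ in the top order, and translates them into the bottom order. It is \emph{symmetric} if one row is the reverse of the other.
\end{defin}

\begin{defin}
The suspensions of an irreducible permutation are translation surfaces in one component of a stratum. The permutation is of \emph{type W} if the two ends of the interval are different zeros of the suspension.
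\end{defin}

\begin{theorem}\label{thm:main}
For every odd $d\ge5$, almost every symmetric $d$-IET is 2-simple.

More generally, let $\pi$ be of type W, with suspensions in $\cH(k,l)$ for odd $k$ and $l$, or in $\cH^{\rm hyp}(g-1,g-1)$ for some $g\ge2$. Then the IET with permutation $\pi$ and lengths $\lambda$ is 2-simple for Lebesgue almost every $\lambda$.
\end{theorem}

The first statement is a case of the second, since the symmetric permutation on $2g+1$ letters is of type W and belongs to $\cH^{\rm hyp}(g-1,g-1)$. Veech \cite[Question 4.9]{V1} asked whether typical IETs are 2-simple. Chaika and Eskin \cite{CE} proved that typical 3-IETs are not, and that their self-joinings form a Poulsen simplex, that is, the ergodic ones are dense. They asked what happens for other permutations. Theorem~\ref{thm:main} shows that three intervals are the exception among symmetric exchanges of an odd number of intervals.

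\begin{cor}\label{cor:main}
Let $\pi$ be as in Theorem~\ref{thm:main}. For almost every $\lambda$:
\begin{enumerate}
\item every automorphism commuting with $T$ is a translation on each piece of a countable measurable partition;
\item the self-joinings of $T$ do not form a Poulsen simplex;
\item $T$ is simple of all orders and has no non-trivial proper factor.
\end{enumerate}
\end{cor}

We do not treat permutations with three or more zeros, or permutations that are not of type W. The construction in \cite{CE} rests on two homologous cylinders that separate the ends of the interval, and our hypothesis excludes homologous cylinders altogether. This suggests:

\begin{ques}
Is almost every IET of type W 2-simple whenever no two homologous cylinders can separate the ends of the interval?
\end{ques}

Here is the plan. Suppose that $T^n$ is close to an ergodic self-joining other than the product. Section~\ref{sec:parallel} implies that, at each of a sequence of scales, the orbit of $T^nx$ follows that of $x$ with a small delay, for most $x$. We must show that the delay is the same for most $x$. From one scale to the next it changes by the length of an orbit segment, and in Section~\ref{sec:proof} we show that the absolute homology class of this segment does not depend on $x$. For type W, however, the absolute class does not determine the length. The central step is therefore Theorem~\ref{thm:lift}: if most orbit segments of a given length have the same absolute class, then most have the same visit vector. The exceptional set grows only by a constant factor, so the losses can be summed over all scales.

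\medskip\noindent
\textbf{Context of our results:} Individual simple IETs were found by del Junco \cite{dJ} and by Ferenczi, Holton and Zamboni \cite{FHZ} on three intervals, and by Ferenczi and Zamboni \cite{FZ} on four. These examples form sets of measure zero. Typical IETs are rigid and of rank one \cite{V2}. Such maps can be simple, as del Junco and Rudolph showed \cite{dJR}, but generic automorphisms are not \cite{Ag}. Even primeness does not help: Chaika and Kra \cite{CK} built a rigid rank one prime map with a Poulsen simplex of self-joinings.

We use King's theorem that the ergodic self-joinings of these maps are limits of powers \cite{K,CE}, and Veech's argument for weak mixing in type W \cite{V2}. Decomposing a measure into circuits of a Rauzy graph goes back to Boshernitzan \cite{Bo}. Making one interval very short is a device from \cite{KZ,AV}. Lemma~\ref{lem:dioph} is a counting argument of Erd\H os--Kahane type; compare \cite{AF,BS}. For the intersection form on discrete exchanges see also \cite{FZ2}.

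\section{Distinct cylinders are not homologous}\label{sec:prelim}

From now on $\pi$ is as in Theorem~\ref{thm:main}, and we work in its Rauzy class. See \cite{Vi} for background. For a permutation in the class put
\[
\Omega_{ab}=\one[b\text{ precedes }a\text{ on the bottom}]-\one[b\text{ precedes }a\text{ on top}],
\]
and $\ip uv=u\cdot\Omega v$. The \emph{visit vector} $\Phi_n(x)\in\Z^d$ counts the visits of $x,\dots,T^{n-1}x$ to the intervals $I_a$. We set $\Phi_{-n}(x)=-\Phi_n(T^{-n}x)$. Then
\[
T^nx-x=\ip{\Phi_n(x)}{\lambda}.
\]
We use one symbol for a word and for the vector counting its letters, and $|u|$ is the length of a word $u$. For $c\in\Z^d$ let $n(c)=\sum c_a$ and $\|c\|=\sum|c_a|$.

A suspension $X$ is glued from a polygon with two copies of each of $d$ sides. Counting crossings of the sides identifies $\Z^d$ with the homology of $X$ minus its zeros. The kernel of the map to $H_1(X;\Z)$ is $\Z^d\cap\ker\Omega=\Z\ell$. If $q$ is the zero that is not the left end of the interval, we may take
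\[
\ell_a=\one[\text{side }a\text{ ends at }q]-\one[\text{side }a\text{ starts at }q].
\]
Thus \emph{every initial partial sum of $\ell$ along either row is $0$ or $1$}, and type W means $n(\ell)=1$. We write $u\equiv v$ if $u-v\in\Z\ell$.

\begin{lemma}\label{lem:NH}
Consider an IET with permutation in the class and lengths $\lambda\in\R^d_{\ge0}$. Suppose that two periodic orbits have visit vectors $u,u'$ with $mu\equiv m'u'$ for some $m,m'\ge1$. Then they have the same itinerary up to a shift.
\end{lemma}

\begin{proof}
The orbits give closed geodesics on a suspension, and these persist when $\lambda$ is perturbed to a positive vector. They are simple and non-separating, so their classes are primitive. Hence they are homologous and parallel. If they lie in one cylinder, their itineraries agree.

Otherwise the central curves of the two cylinders cut $X$ into two pieces, each containing one zero. By Gauss--Bonnet both zeros have even order, so we are in the hyperelliptic case. There the involution preserves each cylinder \cite[\S3.1.2]{DU} and exchanges its two sides. So it exchanges the two pieces, and its $2g+2$ fixed points lie on the two curves. Each curve carries two of them, which forces $g=1$.
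\end{proof}

The next lemma is a form of \cite[Lemma 20]{KZ}; see also \cite{AV}.

\begin{lemma}\label{lem:good}
After relabelling, the class contains a permutation $\pi_1$ with rows $(1,2,\dots,d)$ and $(d,1,\sigma)$, where $\sigma$ is irreducible on $\{2,\dots,d-1\}$.
\end{lemma}

\begin{proof}
Every Rauzy class contains a permutation with rows $(1,P,d)$ and $(d,P',1)$. Suppose that $(P,P')$ is reducible. Its first and last irreducible blocks have at least two letters, because $X$ has no marked points. So $P=xUy$ and $P'=U'xV'yW'$, with letters $x,y$ and with $U',W'$ non-empty. Let $d,x,y,1$ win in turn, until the other row ends in $x,y,1,d$ respectively. This replaces $(P,P')$ by $(Uyx,\,V'yU'xW')$.

A proper set of letters that is initial in both new rows omits $x$. If it contained the first letter $z$ of $U'$, it would contain $y$ and so every letter but $x$, which is impossible. So it precedes $z$ in $Uyx$ and is smaller than the old first block. Repeating, we make $(P,P')$ irreducible. One more move, won by $d$, gives $\pi_1$.
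\end{proof}

For $\pi_1$ one reads off from $\Omega$ that $\ell=\ell'-n(\ell')e_1$, where $\ell'$ generates the integer kernel for $\sigma$. In particular $n(\ell)=0$ for $\pi_1$.

\section{A dominant homology class has a dominant lift}\label{sec:lift}

In this section the permutation is $\pi_1$, so $n(c)$ depends only on $c$ modulo $\ell$. We say that $x$ \emph{realizes} $c$ if $\Phi_{n(c)}(x)\equiv c$. Put
\[
\bad(\lambda,c)=\Leb\{x:\Phi_{n(c)}(x)\not\equiv c\},\qquad
\err(\lambda,c)=\Leb\{x:\Phi_{n(c)}(x)\ne c\}.
\]
Both are even and subadditive in $c$.

\begin{theorem}\label{thm:lift}
There is a constant $C_*$ such that for all $\lambda\in\R^d_{\ge0}$ and $c\in\Z^d$ some $\hat c\equiv c$ satisfies
\[
\err(\lambda,\hat c)\le C_*\bad(\lambda,c).
\]
\end{theorem}

\subsection{Cycles}
If $\lambda$ is integral, $T$ permutes unit intervals. We call them \emph{strands} and number them from left to right. Restricting $T$ to a union of orbits gives another such exchange. An integer vector $\zeta$ is a \emph{cycle} if its exchange has a single orbit, and $\zeta^\infty$ denotes the periodic itinerary. Neither $\bad(\zeta,c)$ nor $\err(\zeta,c)$ changes when a multiple of $\zeta$ is added to $c$.

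Let $\zeta$ be a cycle with $N$ strands. A \emph{step} is a pair of strands $(y,y+1)$, which we denote by $y$. Let $\alpha(y)$ be the visit vector of the orbit segment from $y$ to $y+1$. Thus $0<n(\alpha(y))<N$ and $\ip{\alpha(y)}\zeta=1$. If $y$ and $y+1$ have the same letter, then $Ty$ is a step and $\alpha(Ty)=\alpha(y)$. A \emph{band} is a maximal chain $y,Ty,\dots,T^{r-1}y$ of steps related in this way. Its two sides read the same $r-1$ letters, and different letters just before and just after. There are at most $d-1$ bands.

\begin{lemma}\label{lem:bands}
If $\alpha(y_1)+\dots+\alpha(y_k)-k\alpha(y_0)\in\Z\zeta+\Z\ell$, then the steps $y_0,\dots,y_k$ lie in one band.
\end{lemma}

\begin{proof}
Write the relation as $\sum_y n_y\alpha(y)=m\zeta+w\ell$. Define a function on the strands by $u=\sum_y n_y\one_{S_y}-m$, where $S_y$ is the orbit segment from $y$ up to but excluding $y+1$. The sum of $u$ over $I_a$ is $w\ell_a$. Put
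\[
U(y)=\sum_{x\le y}u(x),\qquad U'(y)=\sum_{Tx\le y}u(x).
\]
Then $n_y=U(y)-U'(y)$, and $U'(Ty)-U(y)=w(\Omega\ell)_a=0$ for $y\in I_a$. So the sum of $n_y$ over a band with first step $y'$ and last step $y''$ is $U(y'')-U'(y')$. By maximality of the band, these two terms are partial sums of $w\ell$ along the top and bottom rows. Hence each band sum is $0$ or $\pm w$.

The band sums add up to zero, and only the band of $y_0$ can have a negative sum. If the lemma fails, then $w\ne0$ and $|w|(\alpha'-\alpha)=m\zeta+w\ell$, where $\alpha=\alpha(y_0)$ and $\alpha'$ belongs to another band. Pairing with $\alpha$ shows that $w$ divides $m$. Comparing lengths then gives $m=0$. So $\alpha'=\alpha\pm\ell$, and both vectors have the same length $t$.

Starting near the right end of the strand $y_0$, we get a periodic orbit of $x\mapsto Tx-1/t$ with visit vector $\alpha$. Likewise there is one with visit vector $\alpha'$. This map orders images as $T$ does, so the two orbits are, up to an order isomorphism, those of the exchange with lengths $\alpha+\alpha'$. This contradicts Lemma~\ref{lem:NH}.
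\end{proof}

\begin{lemma}\label{lem:ineq}
If $\zeta$ has a band with $r$ steps and $n=|n(c)|\le N/2$, then
\[
2\bad(\zeta,c)\ge\min(r,N-r,n).
\]
\end{lemma}

\begin{proof}
We may assume $n(c)=n$. If $y$ and $y+1$ both realize $c$, then $T^ny$ is a step and $\alpha(T^ny)\equiv\alpha(y)$. By Lemma~\ref{lem:bands} it lies in the band of $y$. A band is an arc of the orbit, so $T^n$ moves $\min(r,N-r,n)$ of its steps out of it.
\end{proof}

Two cycles $A,B$ form a \emph{pair with gap $v\ge1$} if $\ip AB=\pm1$ and $A^\infty$, $B^\infty$ can be indexed so that they agree on an interval $[0,|A|+|B|-v-1)$ and differ at the two adjacent positions. We call the common word $W$.

\begin{lemma}\label{lem:pair}
\textup{(i)} Let $\zeta$ have a band with $r$ steps and step vector $A$. Then $A$ and $B=\zeta-A$ form a pair with gap $N-r$. Counted with multiplicity, the $r$-words of $\zeta$ are those of $A$ and $B$ together.

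\textup{(ii)} Let $A,B$ be a pair with gap $v<|B|$. Then $B$ has a band with $|B|-v$ steps. These steps join the positions $i$ and $i+|A|$ for $0\le i<|B|-v$, and their vector is $\pm A$ modulo $\Z B$. In particular $|A|\neq|B|$.
\end{lemma}

\begin{proof}
(i) Let $y$ be the first step of the band. Composing $T$ with the transposition of $y$ and $y+1$ splits the orbit in two. It does not change the order of the images within either part, so $A$ and $B$ are cycles. In the graph whose vertices are $(r-1)$-words and whose edges are $r$-words, $\zeta$ is a closed walk that visits the word of the band at $y$ and at $y+1$. It splits there into the closed walks of $A$ and $B$, whose first edges differ and whose last edges differ. Finally $\ip AB=\ip A\zeta=1$.

(ii) The word $W$ has period $|A|$ and length at least $|A|$. So $B^\infty$ agrees with its shift by $|A|$ on $[0,|B|-v-1)$, and differs from it at the two adjacent positions. The strands at positions $0$ and $|A|$ are neighbours, because $\ip AB=\pm1$.
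\end{proof}

Fix $\beta>0$, small in terms of $d$. An integer vector $\zeta$ is \emph{live} for $c$ if $\bad(\zeta,c)<\beta|\zeta|$, and \emph{dead} otherwise.

\begin{lemma}\label{lem:two}
Let $n(c)\ge1$. Let $\zeta,\zeta'$ be two orbits of one integral exchange, both live for $c$ and of length at most $2d\,n(c)$. Then they have the same itinerary.
\end{lemma}

\begin{proof}
Suppose not, and delete all other orbits. Let the lengths be $N\ge N'$. Replace $c$ by $32000d\,c$, so that $n=n(c)\ge16000N$. Call a strand \emph{fine} if it realizes $jc$ for all $1\le j\le80d$. Since $\beta$ is small, less than one percent of each orbit is not fine. There is $\theta$ with $T^{jn}x=x+j\theta$ for all fine $x$ and all these $j$. Choose fine strands $x\in\zeta$ and $x'\in\zeta'$ with $s=|x-x'|$ minimal.

\step{Step 1: $s<80$.}
Let $z\in\zeta$ and $0<t<N$, and put $f(i,j)=\one[T^ix<T^jz]$. The difference $f(i+1,j+1)-f(i,j)$ is the entry $\Omega_{ab}$, where $T^jz\in I_a$ and $T^ix\in I_b$. Summing gives
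\[
\sum_{i=0}^{n-1}\bigl(f(i,t)-f(i,0)\bigr)+\sum_{j=1}^{t}\bigl(f(n,j)-f(0,j)\bigr)=\ip{\Phi_t(z)}{c}.
\]
The same holds for $x'$. Let $J$ be the interval between $z$ and $T^tz$, including only its left end. Up to sign, the first sum is the number $V_J(x)$ of $0\le i<n$ with $T^ix\in J$. Let $E$ be the union of the interval between $x$ and $x'$ and its translate by $\theta$, including only right ends. It has at most $2s$ strands, and subtracting the two identities gives
\begin{equation}\label{eq:visits}
|V_J(x)-V_J(x')|\le2\,\#\{1\le j\le t:T^jz\in E\}.
\end{equation}

Assume $s\ge80$ and let $L=\lceil40N/s\rceil<N$. The average over $z\in\zeta$ of $\#\{|j|\le L:T^jz\in E\}$ is at most $(2L+1)2s/N\le200$. So this number is at most $2000$ for nine tenths of the $z$. Next consider those $z$ with $|T^tz-z|\ge s$ for all $0<|t|\le L$. Any $L$ consecutive points of the orbit include at most $4N/s$ of them, so they make up at most a tenth of $\zeta$.

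Hence three quarters of the $z\in\zeta$ are fine and are an endpoint of an interval $J$ as above, of length less than $s$, with $|V_J(x)-V_J(x')|\le4000\le n/4N$. We have
\[
V_J(x)\ge\frac n{2N}\#(J\cap\zeta),\qquad V_J(x')\le\frac{2n}{N'}\#(J\cap\zeta'),\qquad\#(J\cap\zeta)\ge1.
\]
So $\#(J\cap\zeta')/N'\ge\#(J\cap\zeta)/8N$. These intervals cover at least $3N/8$ strands of $\zeta$. Passing to a subcover of multiplicity at most two, we see that they cover at least $3N'/128$ strands of $\zeta'$. One of these strands is fine, which contradicts the minimality of $s$.

\step{Step 2.}
For $0\le j\le80d$, follow the pair $(x+j\theta,x'+j\theta)$ until its letters first differ. This takes less than $N+N'<n$ iterates, since periodic words with periods $N,N'$ that agree on $N+N'$ consecutive letters are equal. At that time the two strands are at distance $s$ and straddle a discontinuity, which leaves fewer than $80d$ possibilities. So two values of $j$ lead to the same pair of strands. Between the two times, $x$ and $x'$ go around their orbits $m\ge1$ and $m'\ge1$ times, and their visit vectors are congruent. Thus $m\zeta\equiv m'\zeta'$, contradicting Lemma~\ref{lem:NH}.
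\end{proof}

\subsection{Proof of Theorem~\ref{thm:lift}}
We take $C_*=1/\beta$ and induct on $n=|n(c)|$. We may assume $n(c)=n$. If $n=0$, take $\hat c=0$ when $c\equiv0$, and $\hat c=c$ otherwise. Let $n\ge1$.

\step{Step 1: Removing dead circuits.}
The Rauzy graph has the $(n-1)$-words of $T$ as vertices and the $n$-words as edges. Lebesgue measure is a non-negative circulation on it. Conversely, given a non-negative circulation, resize the interval of each $n$-word to its weight, keeping the order. The result is an exchange with permutation $\pi_1$ whose $n$-words have exactly these weights. So a circulation is determined by its length vector, and $\bad(\cdot,c)$ and $\err(\cdot,\hat c)$ are linear functions of the circulation. A simple circuit is a cycle in which no $(n-1)$-word occurs twice.

A dead cycle satisfies $\err(\zeta,\hat c)\le C_*\bad(\zeta,c)$ for every $\hat c\equiv c$. We may therefore subtract multiples of dead simple circuits until none is left in the support $\Gamma$. Now every non-zero integer circulation on $\Gamma$ is live. If $\Gamma$ is empty we are done.

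Every simple circuit in $\Gamma$ has length $N<2n$. Indeed, if $N\ge2n$, its longest band has $N/d\le r<n$ steps, and Lemma~\ref{lem:ineq} shows that it is dead.

\step{Step 2: The shape of $\Gamma$.}
The circulations form a cone of dimension at most $d$, so at most $d$ simple circuits cover $\Gamma$. By Lemma~\ref{lem:two}, all orbits of their sum have the same itinerary. So one live cycle $\zeta$, of length $N\le2dn$, uses every edge of $\Gamma$. A vertex with $k$ outgoing edges gives $k-1$ bands of $\zeta$ with at least $n$ steps, and different vertices give different bands. Two such bands would force $2\bad(\zeta,c)\ge n$ by Lemma~\ref{lem:ineq}, which is false.

So there are two cases. If $\Gamma$ is one simple circuit $\zeta$, replace $c$ by $c-\zeta$ and apply the induction hypothesis. Otherwise $\Gamma$ has just one branching vertex and exactly two simple circuits, $A$ and $B$, with $|A|\le|B|$. Each has an edge that the other lacks, so Lemma~\ref{lem:two} shows that $A+B$ is a cycle. It has a band with at least $n$ steps, and splitting along this band returns $A$ and $B$. Thus $A,B$ is a pair, with gap $v\le|A|+|B|-n$. Apply Lemma~\ref{lem:ineq} to $A+B$, replacing $c$ by $A+B-c$ if necessary. As $|A|+|B|<4n$, it gives
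\begin{equation}\label{eq:gap}
v<2\beta(|A|+|B|)<8\beta n .
\end{equation}
In particular $|B|\ge4v$.

\step{Step 3: The Euclidean algorithm.}
Let $\Lambda=\Z A+\Z B$. Since $\lambda$ is a combination of $A$ and $B$, there are identities
\begin{equation}\label{eq:terms}
\bad(\lambda,c)=\sum_iw_i\bad(\zeta_i,c-\mu_i),\qquad
\err(\lambda,\hat c)=\sum_iw_i\err(\zeta_i,\hat c-\mu_i),
\end{equation}
valid for all $\hat c\equiv c$, with $w_i\ge0$, $\zeta_i\in\{A,B\}$ and $\mu_i\in\Lambda$.

Suppose that the longer cycle $B$ has $|B|\ge4v$. In each term with $\zeta_i=B$, change $\mu_i$ by a multiple of $B$ so that $|n(c-\mu_i)|\le|B|/2\le|B|-v$. By Lemma~\ref{lem:pair}, this term is the sum of the corresponding terms for $A$ and $B-A$, and these cycles form a pair with the same gap and the same lattice. Repeat as long as possible. We end with \eqref{eq:terms} for a pair, again called $A,B$, such that
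\[
|A|<|B|,\qquad 2v<|B|<4v .
\]
Here $A+B$ is the last cycle that was split. Dead terms may be discarded as before.

\step{Step 4: For $\zeta\in\{A,B\}$ and $\mu\in\Lambda\setminus\Z\zeta$ we have $\bad(\zeta,\mu)\ge|\zeta|/4$.}

First let $|\zeta|>v$. Take the band given by Lemma~\ref{lem:pair}(ii), with step vector $\alpha$. Then $\mu\in k\alpha+\Z\zeta$ for some $k\neq0$, and we may assume $k>0$. If $x$ realizes $\mu$, then $T^{n(\mu)}x=x+k$, and by Lemma~\ref{lem:bands} all the steps $x,\dots,x+k-1$ lie in this band. So at least $v$ strands fail to realize $\mu$.

Now let $\zeta=A$ and $|A|\le v$. Reduce $\mu$ modulo $A$ so that $0\le n(\mu)<|A|$. Suppose that $\mu$ is realized at a position $i\in[0,|A|)$ of $A^\infty$. As $|W|\ge2|A|$, it is also realized at position $i$ of $B^\infty$. By the previous paragraph, or trivially if $\mu\in\Z B$, the strands of $B$ at positions $i$ and $i+n(\mu)$ are joined by steps of the band. These two positions lie in $[0,|B|)$, and each step of the band joins two positions in $[0,|B|)$ that differ by $|A|$. Hence $|A|$ divides $n(\mu)$. So $n(\mu)=0$ and $\mu\equiv0$, which is impossible because $\ip\mu A\ne0$. Thus no strand of $A$ realizes $\mu$.

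\step{Step 5: The live terms have a common class.}
By Step 4 and subadditivity, the live terms with $\zeta_i=\zeta$ all have the same $\mu_i$ modulo $\Z\zeta$.

Suppose that some term $(B,c')$, with $c'=c-\mu$, is live. Normalize it so that $n'=|n(c')|\le|B|/2$. Lemma~\ref{lem:ineq} gives $n'<8\beta v$. The $n'$-words inside $W$ start at more than $|A|+v/2$ consecutive positions. These positions contain $k$ full periods of $A$ with $k|A|\ge v/4$, and they cover each strand of $B$ at most twice. Hence
\[
k\bad(A,c')\le2\bad(B,c')<8\beta v\le32\beta k|A| .
\]
By Step 4, every live term with $\zeta_i=A$ has $\mu_i\in\mu+\Z A$. So all live terms can be given the same $\mu$. If no term with $\zeta_i=B$ is live, the same is true, with $n'\le|A|/2$.

In both cases $n'<2v<n$ by \eqref{eq:gap}. The live terms add up to $\bad(\lambda',c')$ and $\err(\lambda',\hat c-\mu)$ for a non-negative combination $\lambda'$ of $A$ and $B$. Indeed, in the second case only $A$ occurs. In the first, $n'<v<|A|+|B|-v$, so $A$ and $B$ are circulations on the graph of $n'$-words of $A+B$. The induction hypothesis for $(\lambda',c')$ completes the proof. \qed

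\section{Correlated orbits are parallel}\label{sec:parallel}

Let $T$ be a typical exchange of $[0,1)$ with permutation $\pi$. Each level of Rauzy--Veech induction divides $[0,1)$ into $d$ towers of intervals, called \emph{floors}. A Rauzy path has a non-negative matrix $M$. It sends the length vector and visit vectors at the end of the path to those at its start, and $M^{\mathsf T}$ sends the height vector at the start to that at the end. It respects the forms $\ip\cdot\cdot$ and, up to sign, the vectors $\ell$. Since $\pi$ is of type W, the height vector $h$ at every level satisfies
\begin{equation}\label{eq:W}
h\cdot\ell=\pm1 .
\end{equation}

Two points are \emph{parallel} on a time interval if their $T$-itineraries agree there. We use three standard facts.
\begin{itemize}
\item[(R1)] Points that are parallel on $[-\max h_a,\max h_a]$ lie in the same floor. This is because each endpoint of a floor meets a discontinuity of $T$ within that time.
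\item[(R2)] Different points of an orbit that are fewer than $\min h_a$ iterates apart lie in different floors.
\item[(R3)] For each permutation, the heights of zippered rectangles form an open cone $H^+$ of positive vectors in $\ell^\perp$. If an open convex cone in $\R^d$ meets $H^+$, it contains all columns of $M^{\mathsf T}$ for some path ending at this permutation. Indeed, by recurrence, the backward path of almost every zippered rectangle contains a given positive loop infinitely often, so the columns converge projectively to its height vector.
\end{itemize}

A \emph{test function} of a given level is a function
\[
F(x,y)=\bigl(f_1(Tx)-f_1(x)\bigr)f_2(y),
\]
where $f_1,f_2$ take values in $[-1,1]$ and are constant on the floors of that level.

\begin{prop}\label{prop:block}
For every $\tau\in(0,1)$ there are a Rauzy path $\gamma$, a marked visit of $\gamma$ to $\pi_1$, and constants $C_0\geq1$ and $K_0\ge10C_0$ with the following property. Suppose that $\gamma$ occurs in the path of $T$, and let $H$ be the least height at the marked level. Then:
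\begin{enumerate}
\item[(a)] All heights at the marked level are at most $C_0H$.
\item[(b)] The distance between points that are parallel on $[-K_0H,K_0H]$ is less than half the width of every tower at that level.
\item[(c)] If membership in a set $Y$ is determined by the itinerary on $[-4C_0H,4C_0H]$, then every $x$ has $T^sx\in Y$ for at least $H\Leb(Y)$ times $|s|\le K_0H$.
\item[(d)] Let $F$ be a test function of a level preceding this occurrence, and let $K\ge K_0$. Suppose that $F(T^sx,T^sy)$ has average at least $\tau/2$ over every subinterval of $[-(K+K_0)H,(K+K_0)H]$ of length at least $H/K_0$. Then for some $|m|\le H/10$ the points $x$ and $T^{-m}y$ are parallel on $[-KH,KH]$.
\end{enumerate}
\end{prop}

\subsection{Proof of Proposition~\ref{prop:block}}
We build an exchange with one wide cylinder. An orbit inside the cylinder will be uncorrelated with an orbit outside it.

\step{Step 1: Twisted sums.}
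Fix a bounded open set $V_0\subset H^+$ for $\pi_1$ on which all coordinates lie in $(1,C_1)$, and let $\epsilon=\tau/8dC_1$. Let $T'$ be a typical exchange with permutation $\sigma$ and lengths $\lambda'$. We claim that there is $n_1>16C_1/\tau$ such that
\begin{equation}\label{eq:twist}
|\chi(\ell')-1|\cdot\Bigl|\sum_{k:\,w_k=a}\chi(w_0\cdots w_{k-1})\Bigr|\le\epsilon n_1
\end{equation}
for every $n_1$-word $w$ of $T'$, every letter $a$ and every character $\chi$ of $\Z^{d-2}$.

Veech \cite[\S7]{V2} proved that, for almost every $\lambda'$, the cocycle $\chi(\Phi_k)$ can be a measurable coboundary only if $\chi(\ell')=1$. So if $\chi(\ell')\ne1$, the averages $\frac1n\sum_{k<n}\chi(\Phi_k)\one_{I_a}\circ T'^k$ tend to zero in $L^1$. Fix $n$ for which they are small; they remain small for nearby $\chi$. Cutting a long sum into blocks of length $n$ and using unique ergodicity, we get a bound that is uniform in the point. Compactness of $\{\chi:|\chi(\ell')-1|\ge\epsilon\}$ now gives \eqref{eq:twist}.

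\step{Step 2: The model.}
Let $T_*$ have permutation $\pi_1$ and typical lengths $\lambda=(\lambda_1,\lambda',t)$, with $t$ small. It acts as $x+t$ on $I_1$ and as $T'x+t$ on the middle intervals, and it maps $I_d$ to $[0,t)$. An itinerary alternates between \emph{runs} of the letter $1$ and \emph{passages}. A passage starts in $J=[\lambda_1,\lambda_1+t)$ and consists of middle letters followed by one $d$. The different passages correspond to subintervals of $J$. There are at most $d$ of them, since each discontinuity is met by at most one orbit segment of a passage. There are at least two, since the coordinates of $\lambda$ are rationally independent. By Keane's condition for $T'$, as $t\to0$ all runs and passages become long, and every $n_1$-word in the middle letters is a word of $T'$.

\emph{Different passages $u,u'$ are not congruent modulo $\Z e_1$.} Suppose $u-u'\equiv me_1$. Changing $\lambda_1$ does not change the passages, and we can choose it so that $\ip u\lambda=-kt$ with $k$ a large integer. Then $u1^k$ and $u'1^{k+m}$ are periodic itineraries with congruent vectors, contradicting Lemma~\ref{lem:NH}.

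\emph{The distance from $u-u'$ to $\R\ell$ tends to infinity as $t\to0$.} Otherwise $u-u'\equiv v$ for a fixed $v$ along a sequence $t\to0$. We have $v_d=0$ and $|\ip v\lambda|<2t$. In the limit the middle part of $v$ pairs to zero with $\lambda'$, so it lies in $\Z\ell'$ by rational independence. Then $v$ is congruent to a multiple of $e_1$, which we have excluded.

Let $R=(n_1+2)C_1$. We can now fix $t$, and then a point of $V_0$, such that all $h$ in a neighbourhood $V\subset(1,C_1)^d$ of this point satisfy
\begin{equation}\label{eq:sep}
|h\cdot(u-u')|>4R\quad\text{for all passages }u\ne u',
\end{equation}
and such that all runs and passages have more than $10R$ letters.

\emph{Passages determine runs.} Take two bi-infinite sequences in the subshift of $T_*$ with the same sequence of passages. Let $x_k,y_k\in\bar J$ be the starting points of their $k$th passages. Then $y_k-x_k$ is constant modulo $t$, and the $x_k$ are dense in $J$. So rotation of $\R/t\Z$ by this constant maps the closed arc of a passage into itself, and the constant is zero. Since $x_k$ and $y_k$ lie in a common interval shorter than $t$, they are equal. Hence the runs agree. By compactness there is $K_1$ such that, in any word of $T_*$, the $K_1$ passages on each side of a run determine its length.

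All these properties of $T_*$ concern words of bounded length. So they hold for all lengths in a projective neighbourhood $U$ of $\lambda$.

\step{Step 3: Alignment.}
Suppose that at some level, called the base level, $T$ has permutation $\pi_1$, lengths in $U$, and heights $h\in H_0V$ for some $H_0>0$. Let $F$ be a test function of an earlier level. Suppose that $F(T^sx,T^sy)$ has average at least $\tau/2$ on every subinterval of length at least $H_0$ of a long time interval.

We claim that there is no subinterval of length $2RH_0$ on which one point is in a run and the other is in a passage. Otherwise the point in the passage climbs $n_1$ whole towers with middle letters $w_0,w_1,\dots$, entering them at times $s_k=s_0+h\cdot(w_0\cdots w_{k-1})$. We sum by parts if the point in the run is $y$. Up to a sign, a shift of $G$ and an error of at most $4$, the sum of $F$ over this time is then
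\[
\sum_k\sum_{0\le s<h_{w_k}}\phi_{w_k}(s)\bigl(G(s_k+s+1)-G(s_k+s)\bigr),
\]
where $|\phi_a|\le1$, $|G|\le1$ and $G$ has period $h_1$. Write $G(s)=\sum\hat G(z)z^s$, with $z$ ranging over the $h_1$th roots of unity, and put $\hat\phi_a(z)=\sum_{s<h_a}\phi_a(s)z^s$. The sum equals
\[
\sum_a\sum_z\hat G(z)\,\hat\phi_a(z)\,(z-1)\sum_{k:\,w_k=a}z^{s_k}.
\]
The character $\chi(v)=z^{h\cdot v}$ has $\chi(e_1)=1$, so $\chi(\ell')=\chi(\ell)=z^{\pm1}$ by \eqref{eq:W}. Also $\sum|\hat G|^2\le1$ and $\sum|\hat\phi_a|^2\le(h_1+h_a)^2$. By \eqref{eq:twist} and Cauchy--Schwarz, the sum of $F$ is at most $2dC_1H_0\epsilon n_1+4<\tau n_1H_0/2$. The time involved is at least $n_1H_0$, so this is a contradiction.

It follows that, away from the ends of the time interval, $x$ and $y$ begin and end their passages within time $2RH_0$ of each other. By \eqref{eq:sep} the passages are the same, and then so are the runs. So for some $|m|\le2RH_0$, the points $x$ and $T^{-m}y$ climb the same towers at the same times. Only a bounded number of towers at each end is lost.

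\step{Step 4: The path.}
By (R3), some path ending at $\pi_1$ forces the heights into the cone over $V$. Continue it along the path of $T_*$, and mark a visit to $\pi_1$ so late that $H\ge20RH_0$. This fixes $C_0$ and gives (a).

Continue still further along the path of $T_*$. Since $T_*$ is uniquely ergodic, this forces the projective lengths at the base level and at the marked level to be as close as we like to those of $T_*$. In particular the former lie in $U$, which gives (d) for large $K_0$. Since $T_*$ is minimal, for large $K_0$ we also get (b), and every $T$-word of length $10C_0H$ occurs in every itinerary within time $K_0H$. Finally, some orbit visits $Y$ at least $H\Leb(Y)$ times during $H$ consecutive iterates, and the word responsible for this has length at most $10C_0H$. This gives (c). \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Fix $\tau$ and the path $\gamma$ from Proposition~\ref{prop:block}. Lengthening $\gamma$ at both ends, we may assume that it is a loop, that it cannot overlap itself, and that the part before the mark has a positive matrix. For almost every $T$ it occurs infinitely often. Number the marked levels $j=0,1,\dots$, and let $\lambda^j$, $h^j$ and $H_j$ be their length vectors, height vectors and least heights. Let $M_j$ be the matrix of the path from level $j-1$ to level $j$, and put $N_j=C_0\|M_j\|$, using the operator norm for $\|\cdot\|$. Then
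\[
5H_{j-1}\le H_j\le\max_ah_a^j\le N_jH_{j-1}.
\]

The matrix $M_j$ is a function of the path $\omega_j$ between two consecutive occurrences of $\gamma$. We use the following standard facts (\cite[\S4]{AGY}, \cite[Lemma 2.1]{AF}). For a probability measure equivalent to Lebesgue measure, $(\omega_j)$ is a stationary ergodic process and $\log N_j$ is integrable. Moreover, the probability of a concatenation of two strings of $\omega$'s is within a constant factor of the product of their probabilities.

\begin{lemma}\label{lem:dioph}
There is $R_1$ such that for almost every $T$ and all large $j$, no vectors $E_i\in\Z^d\setminus\Z\ell$, $j/2\le i\le j$, satisfy
\[
\|E_j\|\le N_{j+1},\qquad\|E_{i-1}-M_iE_i\|\le N_i\one[N_i>R_1],\qquad|h^i\cdot E_i|\le H_i/5 .
\]
\end{lemma}

\begin{proof}
Call $v$ \emph{definite} if, for some real $k$, the entries of $v+k\ell$ are all at least $1$ or all at most $-1$. Since $\ell$ has entries $1$ and $-1$, this forces $|k|\le\|v\|$.

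By (R3), each unit vector orthogonal to $\ell$ is sent by some admissible product of the matrices $M$ to a vector whose entries have one strict sign. By compactness finitely many products suffice. Multiplying them on the left, we can give them a common length $L_0$ and make the entries large. So there is $p>0$ such that for every integer vector $v\not\equiv0$, conditionally on $(\omega_t)_{t>i}$, the vector $M_{i-L_0+1}\cdots M_iv$ is definite with probability at least $p$.

Let $k_j=\lfloor\delta j\rfloor$ with $\delta$ small, and suppose the $E_i$ exist. For $j-k_j\le i\le j$ the ergodic theorem gives $\|E_i\|\le\prod_{i<t\le j+1}2N_t\le e^{j/4}$, while $H_i\ge5^{j/2}$. By \eqref{eq:W} and the bound on $h^i\cdot E_i$, none of these $E_i$ is definite.

Put $D_i=E_{i-1}-M_iE_i$. Define the \emph{cost} of the data $E_j$, $(D_i)_{j-k_j<i\le j}$ to be
\[
\log(2+\|E_j\|)+\sum_{D_i\ne0}\log(2+\|D_i\|).
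\]
Given $\eta>0$, the ergodic theorem lets us choose $R_1$ so that, almost surely, the cost is at most $\eta k_j$ for all large $j$.

Now fix data of cost at most $\eta k_j$, where $\eta<1/2L_0$. The recursion makes $E_i$ a function of $(\omega_t)_{t>i}$. There are at least $k_j/2L_0-1$ disjoint blocks of $L_0$ consecutive indices on which all $D_i$ vanish. So the probability that no $E_i$ is definite or in $\Z\ell$ is at most $e^{-p'k_j}$ for large $j$, where $p'>0$ does not depend on $\eta$. On the other hand, for any $A>d$ the number of such data is at most
\[
e^{A\eta k_j}\Bigl(1+\sum_{v\in\Z^d}(2+\|v\|)^{-A}\Bigr)^{k_j+1}.
\]
This is less than $e^{p'k_j/2}$ if $A$ is large and $\eta$ is then small. The Borel--Cantelli lemma finishes the proof.
\end{proof}

Fix a typical $T$ and an integer $K\ge\max(2K_0,R_1)$. Fix also a test function $F$ and an integer $L$. Below, $j$ is large in terms of $T$, $F$ and $L$, but not in terms of $n$. The constants do not depend on $F$ or $L$. Define
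\begin{gather*}
Z=\Bigl\{(x,y):\sum_{0\le s<L}F(T^sx,T^sy)<\tau L\Bigr\},\qquad Z_n=\{x:(x,T^nx)\in Z\},\\
\cG_j(n,\kappa)=\bigl\{x:\#\{|s|\le r:T^sx\in Z_n\}\le\kappa r\text{ for all }r\ge H_j\bigr\}.
\end{gather*}
The sets $\cG_j(n,\kappa)$ increase with $j$. By the maximal ergodic theorem,
\begin{equation}\label{eq:max}
\Leb\bigl(\cG_0(n,\kappa)\bigr)\ge1-6\Leb(Z_n)/\kappa .
\end{equation}

Let $\kappa_0=\tau/(10K_0(K+K_0))$ and $x\in\cG_j(n,\kappa_0)$. In each subinterval considered in Proposition~\ref{prop:block}(d), the times with $T^sx\in Z_n$ have density at most $\tau/10$. So the hypothesis of (d) holds for $(x,T^nx)$. We obtain a \emph{delay} $m=m_j(n,x)$, with $|m|\le H_j/10$, such that
\begin{equation}\label{eq:delay}
x\text{ and }T^{n-m}x\text{ are parallel on }[-KH_j,KH_j].
\end{equation}
By (R1) and (R2), it is the only $|m|\le H_j/10$ for which these points lie in the same floor of level $j$.

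Put $\Delta=m_{j+1}(n,x)-m_j(n,x)$. Comparing \eqref{eq:delay} at the two levels shows that $x$ and $T^\Delta x$ are parallel on $[-KH_j,KH_j]$. In particular they lie in the same floor of level $j$. Let $c_j(n,x)$ be the visit vector, for the induced map of level $j$, of the orbit segment between the base points below them. Writing $c=c_j(n,x)$, we have
\begin{equation}\label{eq:move}
h^j\cdot c=\Delta,\qquad\|c\|\le\frac{H_{j+1}}{5H_j}\le\frac{N_{j+1}}5,\qquad|\ip c{\lambda^j}|=|T^\Delta x-x|<\tfrac12\min_a\lambda_a^j .
\end{equation}
If $N_{j+1}\le R_1$, then (R1) puts $x$ and $T^\Delta x$ in the same floor of level $j+1$, and (R2) gives $c=0$.

\begin{lemma}\label{lem:class}
Let $\kappa_1=\kappa_0/30K_0$. If $x,x'\in\cG_j(n,\kappa_1)$ and $m_{j+1}(n,x)=m_{j+1}(n,x')$, then $c_j(n,x)\equiv c_j(n,x')$.
\end{lemma}

\begin{proof}
Let $u=m_j(n,x)$, $u'=m_j(n,x')$ and $E_j=c_j(n,x)-c_j(n,x')$. Then $h^j\cdot E_j=u'-u$. By \eqref{eq:delay}, for $|s|\le K_0H_j$ we have $T^sx\in Z_n$ exactly when $T^sx\in Z_u$. So Proposition~\ref{prop:block}(c) gives $\Leb(Z_u)\le K_0\kappa_1$, and the same bound holds for $u'$. By \eqref{eq:max} there is a single point
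\[
z\in\cG_0(u,\kappa_0)\cap\cG_0(u',\kappa_0)
\]
that is more than $H_j/5$ floors from both ends of its tower of level $j$.

For $j/2\le i\le j$ put $u_i=m_i(u,z)$ and $z_i=T^{u-u_i}z$, and define $u_i'$ and $z_i'$ in the same way from $u'$. Note that $u_j=u$ and $u_j'=u'$. Define
\[
E_i=M_{i+1}E_{i+1}+c_i(u,z)-c_i(u',z).
\]
Since $z_{i+1}$ is parallel to $z$, we have $z_i-z_{i+1}=\ip{c_i(u,z)}{\lambda^i}$. By downward induction,
\[
h^i\cdot E_i=u_i'-u_i,\qquad\ip{E_i}{\lambda^i}=\ip{E_j}{\lambda^j}+z_i-z_i'.
\]
So the $E_i$ satisfy the three inequalities of Lemma~\ref{lem:dioph}, and therefore some $E_i\equiv0$.

For this $i$, \eqref{eq:move} gives $|z_i-z_i'|=|\ip{E_j}{\lambda^j}|<\min_a\lambda^j_a$. But $z_i$ and $z_i'$ lie above the same base point in the tower of $z$, and different points above one base point are at least the width of the tower apart. Hence $z_i=z_i'$ and $\ip{E_j}{\lambda^j}=0$. The lengths are rationally independent, so $E_j\equiv0$.
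\end{proof}

\begin{prop}\label{prop:translation}
There is $C=C(\tau)$ with the following property. For all large $j$ and every $n\in\Z$, there are $|m|\le H_j/10$ and $\theta\in\R$ such that \eqref{eq:delay} holds and $T^{n-m}x=x+\theta$ for all $x$ outside a set of measure at most $C\Leb(Z_n)$.
\end{prop}

\begin{proof}
We may assume that $\Leb(Z_n)$ is smaller than a constant of our choice. Let $\kappa=\kappa_1/(K_0+1)$, and drop $n$ from the notation. By downward induction on $i\geq j$ we define numbers $m_i,\theta_i$ and sets $\cA_i\subset\cG_i(\kappa)$, of measure at least $1/2$, on which
\[
m_i(x)=m_i\quad\text{and}\quad T^{n-m_i}x=x+\theta_i .
\]
Start at a level with $H_i\ge10|n|$, taking $m_i=n$, $\theta_i=0$ and $\cA_i=\cG_i(\kappa)$.

Given $\cA_{i+1}$, let $\cA^*$ be the union of the sets $T^s\cA_{i+1}$ over $|s|\le K_0H_{i+1}$. Then $\cA^*\subset\cG_{i+1}(\kappa_1)$, and $m_{i+1}(x)=m_{i+1}$ on $\cA^*$ by uniqueness of the delay. By Lemma~\ref{lem:class}, the values of $c_i(x)$ on the non-empty set $\cA^*\cap\cG_i(\kappa_1)$ are all congruent to one of them, say $c$.

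Let $Y$ be the set of $x$ whose base point of level $i$ does not realize $c$ under the induced map. Then
\[
Y\cap\cA^*\subset\cG_{i+1}(\kappa_1)\setminus\cG_i(\kappa_1).
\]
By \eqref{eq:move} and (R1), membership in $Y$ is determined by the itinerary on $[-4C_0H_{i+1},4C_0H_{i+1}]$. Integrating Proposition~\ref{prop:block}(c) over $\cA_{i+1}$ gives $\Leb(Y)\le6K_0\Leb(Y\cap\cA^*)$.

Apply Theorem~\ref{thm:lift} to $\lambda^i$ and $c$. We get $\hat c\equiv c$ such that the set $\hat Y$ of points whose base point has $\Phi_{n(c)}\ne\hat c$ has measure at most $C_0C_*\Leb(Y)$. Put
\[
m_i=m_{i+1}-h^i\cdot\hat c,\qquad\theta_i=\theta_{i+1}+\ip{\hat c}{\lambda^i},\qquad\cA_i=\bigl(\cA_{i+1}\cap\cG_i(\kappa)\bigr)\setminus\hat Y .
\]
On $\cA_i$ we have $c_i(x)=\hat c$, which gives the two required identities. Moreover
\[
\Leb(\cA_{i+1}\setminus\cA_i)\le\Leb\bigl(\cG_{i+1}(\kappa)\setminus\cG_i(\kappa)\bigr)+6K_0C_0C_*\Leb\bigl(\cG_{i+1}(\kappa_1)\setminus\cG_i(\kappa_1)\bigr).
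\]
Both terms telescope in $i$. By \eqref{eq:max}, the total loss is at most a constant times $\Leb(Z_n)$. In particular the measure stays above $1/2$ and the induction continues.
\end{proof}

We identify an automorphism with the self-joining on its graph.

\begin{cor}\label{cor:limit}
Let $\rho$ be a weak-$*$ limit of powers of $T$ with $\rho(Z)<1/4C$. For all large $j$, independently of $\rho$, there are $|m|\le H_j/10$ and $\theta$ such that each of the following holds with $\rho$-probability at least $3/4$:
\[
T^{-m}y=x+\theta;\qquad x\text{ and }T^{-m}y\text{ are parallel on }[-KH_j,KH_j].
\]
\end{cor}

\begin{proof}
The set $Z$ and the second event are finite unions of rectangles, so their measures converge along a convergent sequence of self-joinings. Apply Proposition~\ref{prop:translation} to the powers, and pass to a subsequence along which $m$ is constant and $\theta$ converges.
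\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $T$ be typical for every rational $\tau\in(0,1)$. By Veech \cite[Theorem 1.4]{V2} and King \cite{K} (see \cite[Corollary 2.3]{CE}), every self-joining of $T$ lies in the closed convex hull of the powers of $T$. Ergodic self-joinings are extreme points, so by Milman's theorem they are limits of powers.

Let $\rho$ be an ergodic self-joining other than the product. Since $T$ is ergodic, $\rho$ is not invariant under $T\times\mathrm{Id}$. The floors generate the Borel sets, so $\int F\,d\rho>\tau$ for some test function $F$ and some rational $\tau\in(0,1)$. By the ergodic theorem, $\rho(Z)<1/4C$ when $L$ is large. Corollary~\ref{cor:limit} shows that $\rho$ gives mass at least $3/4$ to the graph of $x\mapsto T^m(x+\theta)$.

Let $\rho_x$ be the conditional measures of $\rho$ over the first coordinate. The set $\{(x,y):\rho_x(\{y\})>1/2\}$ is invariant and has positive measure, so it has full measure. Thus $\rho$ is carried by the graph of a map $S$ commuting with $T$. Exchanging the coordinates shows that $S$ is invertible.
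\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
(1) We have just seen that $S$ is a translation on a set of positive measure. The images of this set under powers of $T$ cover almost everything, and each power is a piecewise translation.

(2) Take $\tau=1/2$. Let $f_1=\pm1$ alternate along the towers of a high level, and put $\varphi=f_1\circ T-f_1$. Then $|\varphi|=2$ and $\varphi\circ T^2=\varphi$ on most of the interval. With $f_2$ close to $\varphi/2$, the test function has integral greater than $1$ for both $\mathrm{Id}$ and $T^2$. So $\rho=\frac12(\mathrm{Id}+T^2)$ has $\rho(Z)<1/4C$ for large $L$. It gives mass at most $1/2$ to every graph. By Corollary~\ref{cor:limit} it is not a limit of powers, and hence not a limit of ergodic self-joinings.

(3) The map $T$ is weakly mixing and rigid \cite{V2}, so its spectrum is singular. By Host's theorem \cite{H}, its pairwise independent self-joinings of every order are products. With 2-simplicity this is simplicity of all orders.

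By Veech's theorem \cite{V1}, every non-trivial factor of a 2-simple map consists of the sets fixed by a compact subgroup $\mathcal K$ of the centralizer. We show that $\mathcal K$ is trivial. For $S\in\mathcal K$ take $f_1$ as above and $f_2$ close to $\varphi\circ S^{-1}/2$. For large $L$ the graph of $S$ gives $Z$ mass less than $1/4C$, and this is an open condition on $S$. By compactness and Corollary~\ref{cor:limit}, for all large $j$ every $S\in\mathcal K$ has an integer $|m(S)|\le H_j/10$ such that $x$ and $T^{-m(S)}Sx$ are parallel on $[-KH_j,KH_j]$ for three quarters of the $x$.

Given $S,S'\in\mathcal K$, choose $x$ so that this holds for $S'$ and $SS'$ at $x$, and for $S$ at $S'x$. Then (R1) and (R2) give $m(SS')=m(S)+m(S')$. A bounded homomorphism to $\Z$ is zero. So for all large $j$, the points $x$ and $Sx$ share a floor of level $j$ for three quarters of the $x$. Thus $S$ fixes a set of positive measure, and $S=\mathrm{Id}$ by ergodicity.
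\end{proof}

\begin{thebibliography}{99}
\bibitem{Ag} O. Ageev, \emph{A typical dynamical system is not simple or semisimple}, Ergodic Theory Dynam. Systems 23 (2003).
\bibitem{AF} A. Avila and G. Forni, \emph{Weak mixing for interval exchange transformations and translation flows}, Ann. of Math. 165 (2007).
\bibitem{AGY} A. Avila, S. Gou\"ezel and J.-C. Yoccoz, \emph{Exponential mixing for the Teichm\"uller flow}, Publ. Math. IH\'ES 104 (2006).
\bibitem{AV} A. Avila and M. Viana, \emph{Simplicity of Lyapunov spectra: proof of the Zorich--Kontsevich conjecture}, Acta Math. 198 (2007).
\bibitem{Bo} M. Boshernitzan, \emph{A unique ergodicity of minimal symbolic flows with linear block growth}, J. Analyse Math. 44 (1984/85).
\bibitem{BS} A. Bufetov and B. Solomyak, \emph{The H\"older property for the spectrum of translation flows in genus two}, Israel J. Math. 223 (2018).
\bibitem{CE} J. Chaika and A. Eskin, \emph{Self-joinings for 3-IETs}, arXiv:1805.11167.
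\bibitem{CK} J. Chaika and B. Kra, \emph{A prime system with many self-joinings}, arXiv:1902.02421.
\bibitem{DU} V. Delecroix and C. Ulcigrai, \emph{Diagonal changes for surfaces in hyperelliptic components}, arXiv:1310.1052.
\bibitem{dJ} A. del Junco, \emph{A family of counterexamples in ergodic theory}, Israel J. Math. 44 (1983).
\bibitem{dJR} A. del Junco and D. Rudolph, \emph{A rank-one, rigid, simple, prime map}, Ergodic Theory Dynam. Systems 7 (1987).
\bibitem{FHZ} S. Ferenczi, C. Holton and L. Zamboni, \emph{Joinings of three-interval exchange transformations}, Ergodic Theory Dynam. Systems 25 (2005).
\bibitem{FZ} S. Ferenczi and L. Zamboni, \emph{Eigenvalues and simplicity of interval exchange transformations}, Ann. Sci. \'Ec. Norm. Sup\'er. 44 (2011).
\bibitem{FZ2} S. Ferenczi and L. Zamboni, \emph{Order symmetry and orthogonality of trajectories in discrete interval exchange transformations}, arXiv:2607.03785.
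\bibitem{H} B. Host, \emph{Mixing of all orders and pairwise independent joinings of systems with singular spectrum}, Israel J. Math. 76 (1991).
\bibitem{K} J. King, \emph{Flat stacks, joining-closure and genericity}, preprint, 2001.
\bibitem{KZ} M. Kontsevich and A. Zorich, \emph{Connected components of the moduli spaces of Abelian differentials with prescribed singularities}, Invent. Math. 153 (2003).
\bibitem{V1} W. Veech, \emph{A criterion for a process to be prime}, Monatsh. Math. 94 (1982).
\bibitem{V2} W. Veech, \emph{The metric theory of interval exchange transformations I. Generic spectral properties}, Amer. J. Math. 106 (1984).
\bibitem{Vi} M. Viana, \emph{Ergodic theory of interval exchange maps}, Rev. Mat. Complut. 19 (2006).
\end{thebibliography}

\end{document}
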